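\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hmargin=28mm,vmargin=26mm]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\K}{\mathcal K}\newcommand{\Zs}{\mathcal Z}\newcommand{\UQ}{\mathcal Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}\newcommand{\Pp}{\mathcal P}
\newcommand{\Hh}{\mathcal H}\newcommand{\KK}{\mathfrak K}\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}\newcommand{\id}{\mathrm{id}}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\Prim}{\operatorname{Prim}}

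\begin{document}
\title[A criterion for approximate subhomogeneity]{A criterion for approximate subhomogeneity of $\Zs$-stable $C^*$-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which separable, $\Zs$-stable $C^*$-algebras of real rank zero are approximately subhomogeneous, with no restriction on the ideal lattice or on the index maps. They are the nuclear ones whose ideals satisfy the UCT and whose projection monoid maps to a dimension group with the same traces. Every such algebra is an inductive limit of subhomogeneous algebras of topological dimension at most three, and dimension two does not suffice. For extensions with a simple ideal and a quotient of stable rank one, the criterion shows that the trace obstruction of Liu and Zhang is the only obstruction beyond stable finiteness.
\end{abstract}

\maketitle

\section{Introduction}

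The classification of $C^*$-algebras of real rank zero began with algebras given as inductive limits of homogeneous or subhomogeneous blocks \cite{Ell93,DG}. A basic problem is to recognize, from intrinsic data, when an algebra is approximately subhomogeneous (ASH). In the simple case classification gives an answer: a unital, simple, separable, nuclear, finite, $\Zs$-stable algebra is ASH if it satisfies the universal coefficient theorem (UCT) \cite{Ell96,EGLN,TWW,CETWW}.

In the presence of ideals, the known criteria concern special extensions. Extensions of AF algebras are AF, and Lin and R{\o}rdam showed that an extension of AT algebras of real rank zero is of the same type exactly when both boundary maps vanish \cite{LR}. Brown and Dadarlat found extensions of real rank zero which are not ASH because they are not strongly quasidiagonal \cite{LBD}. Recent work shows that neither the boundary maps nor quasidiagonality decide the question. ASH algebras of real rank zero need not be $K$-pure \cite{AEGL}, and Liu and Zhang constructed a $\Zs$-stable one with nonzero index map \cite{LZ}. They also constructed a strongly quasidiagonal extension with the same six-term sequence which is not ASH, because a trace on the ideal does not vanish on the index. Eckhardt found the same obstruction to finite decomposition rank \cite{Eck}; see also \cite{Ext} for extensions with AF ideal and AT quotient.

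We solve the recognition problem for all $\Zs$-stable algebras of real rank zero. A \emph{rank map} for $A$ is an additive map $\lambda\colon V(A)\to G^+$, where $G$ is a countable rational dimension group, such that every additive map $V(A)\to[0,\infty]$ factors uniquely through $\lambda$.

\begin{mainthm}\label{thm:A}
Let $A$ be a separable, $\Zs$-stable $C^*$-algebra of real rank zero. The following are equivalent.
\begin{enumerate}
\item[(i)] $A$ is ASH.
\item[(ii)] $A$ is an inductive limit of subhomogeneous algebras of topological dimension at most three.
\item[(iii)] $A$ is nuclear, its ideals satisfy the UCT, and it has a rank map.
\item[(iv)] $A$ is nuclear, its ideals satisfy the UCT, and it embeds in an AF algebra to which every lower semicontinuous trace of $A$ extends uniquely.
\end{enumerate}
\end{mainthm}

Thus, given nuclearity and the UCT, approximate subhomogeneity is a property of the monoid $V(A)$. For many extensions the natural map to $K_0(A)\otimes\Q$ can serve as $\lambda$. This gives a converse to \cite[Corollary~5.5]{LZ}.

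\begin{mainthm}\label{thm:B}
Let $A$ be separable, nuclear, $\Zs$-stable and of real rank zero, with ideals satisfying the UCT. Suppose that $A/J$ has stable rank one for some ideal $J$ whose ideals are totally ordered. The following are equivalent.
\begin{enumerate}
\item[(i)] $A$ is ASH.
\item[(ii)] $A$ is locally subhomogeneous.
\item[(iii)] All quotients of $A$ are stably finite, and for every ideal $I$, every densely finite lower semicontinuous trace on $I$ vanishes on the image of $\delta_1\colon K_1(A/I)\to K_0(I)$.
\end{enumerate}
\end{mainthm}

The implication (i)$\Rightarrow$(ii) in Theorem~\ref{thm:A} is a subhomogeneous counterpart of the dimension reduction for AH algebras of real rank zero on which \cite{DG} rests. The ASH example in \cite{LZ} has two-dimensional blocks. Our last result shows that a third dimension can be needed.

\begin{mainthm}\label{thm:C}
There is a separable, unital, $\Zs$-stable ASH algebra of real rank zero, with four primitive ideals, which is not an inductive limit of subhomogeneous algebras of topological dimension at most two.
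\end{mainthm}

The main work is (iii)$\Rightarrow$(ii) in Theorem~\ref{thm:A}. We realize the rank map by an embedding $\rho$ of $A$ in an AF algebra $D$. We then build a three-dimensional ASH algebra which is equivalent to $A$ over $D$ in ideal-related $KK$-theory. Finally, we turn this equivalence into an inductive limit decomposition by moving all errors into a tracially small summand of $\id_A$. The combination of a small summand with stable uniqueness comes from the simple case \cite{Lin,DE}, and the use of mapping cylinders from \cite{Ell96}. Other sources are credited where they enter. The recent theorem that separable nuclear $\Zs$-stable algebras have nuclear dimension at most one \cite{OAI} is used once, in Lemma~\ref{lem:compare}.

Section~2 fixes terminology. In Section~\ref{sec:rank} we construct rank maps for ASH algebras, and in Section~\ref{sec:approx} we set up a calculus of approximate morphisms. The embedding $\rho$ is constructed in Section~\ref{sec:AF} and the model in Section~\ref{sec:model}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:ASH}, and Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:ext}.

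\section{Preliminaries}

We write $\K$ for the compact operators, $\UQ$ for the universal UHF algebra, and $I_x$ for the ideal generated by $x\in V(A)$. Ideals of the form $I_x$ are called \emph{compact}. A \emph{functional} on a commutative monoid is a monoid homomorphism to $[0,\infty]$. If $A$ is exact and has real rank zero, the functionals on $V(A)$ correspond to the lower semicontinuous traces on $A$ \cite{ERS,Haa}. We refer to \cite{Bla} for $K$-theory, and use the following standard facts.
\begin{enumerate}
\item[(P1)] If $A$ has real rank zero, then $V(A)$ has refinement, its order ideals correspond to the ideals of $A$, and $V(A/I)=V(A)/V(I)$ \cite{AGOP}.
\item[(P2)] If $A$ is $\Zs$-stable, then $V(A)$ is almost unperforated, so $x\le y$ whenever $\tau(x)\le(1-\eps)\tau(y)$ for some $\eps\in(0,1)$ and all functionals $\tau$. If $A$ also has real rank zero, then for all $x$ and $k$ there is $y$ with $ky\le x\le(k+1)y$; see \cite{Ror}.
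\item[(P3)] If $x,y\in V(A)$ are full and agree in $K_0(A)$, then $kx=ky$ for some $k\ge1$.
\end{enumerate}

\begin{lemma}\label{lem:rank}
Let $A$ have real rank zero and let $G$ be a countable rational dimension group. An additive map $\lambda\colon V(A)\to G^+$ is a rank map if and only if
\begin{enumerate}
\item[(R1)] $\lambda(x)\le\lambda(y)$ implies $\tau(x)\le\tau(y)$ for every functional $\tau$ on $V(A)$, and
\item[(R2)] for $g\in G^+$ and rational $\eps>0$ there are $x\in V(A)$ and $t\in\Q_{>0}$ with $(1-\eps)g\le t\lambda(x)\le g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (R1) and (R2), and put $\tilde\tau(g)=\sup\{t\tau(x):t\lambda(x)\le g\}$. For $x,t$ as in (R2) we have $(1-\eps)\tilde\tau(g)\le t\tau(x)\le\tilde\tau(g)$. Hence $\tilde\tau$ is additive, and it is the only functional with $\tilde\tau\lambda=\tau$.

A rank map clearly satisfies (R1). Let $O$ be the order ideal generated by $g\ne0$. Uniqueness for $\{0,\infty\}$-valued functionals shows that $O$ is generated by some $\lambda(y)$, and $\lambda^{-1}(O)=V(I_y)$ by (R1). Extending positive functionals on $O$ by $\infty$, we see that they are determined by their values on $\lambda(V(I_y))$. By the Hahn--Banach theorem there are $z\in K_0(I_y)$ and $t\in\Q_{>0}$ with $1-\eps<s(t\lambda(z))<1$ for all states $s$ on $(O,g)$. Every state on $K_0(I_y)$ is a multiple of some $s\lambda$, and so is strictly positive on $z$. Thus a multiple of $z$ is the class of a projection, which gives (R2).
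\end{proof}

\begin{definition}
An algebra $A$ satisfies \emph{condition} (T) if $x+z=y+z$ in $V(A)$ implies $\tau(x)=\tau(y)$ for every functional $\tau$.
\end{definition}

A rank map implies (T). In real rank zero, (T) passes to ideals and quotients by (P1). It is also equivalent to condition (iii) of Theorem~\ref{thm:B}. Indeed, stable finiteness of all quotients says that $x+z=y+z$ implies $I_x=I_y$, and the image of $\delta_1$ is the kernel of $K_0(I)\to K_0(A)$.

\begin{definition}
The \emph{topological dimension} of a subhomogeneous algebra $S$ is $\max_k\dim\Prim_k(S)$, where $\Prim_k(S)$ is the space of $k$-dimensional irreducible representations. A \emph{filtration} is an increasing sequence of subhomogeneous subalgebras, called \emph{stages}, with dense union. AF algebras are filtered by finite-dimensional stages, and $B\otimes\K$ is filtered by $B_n\otimes M_n$.
\end{definition}

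\begin{definition}[\cite{DM}]
A \emph{$C^*$-algebra over} a space $X$ is an algebra $B$ with a map $U\mapsto B(U)$ from open sets to ideals which preserves suprema and finite infima. It is \emph{continuous} if all infima are preserved. When $X=\Prim(A)$ we index by the ideals $I$ of $A$. If $B$ is continuous, $I_b$ denotes the least $I$ with $b\in B(I)$. We say that $B$ has \emph{full projections} if $B(I)$ contains a full projection for every compact $I$.
\end{definition}

\begin{proposition}[\cite{DM,GabeL,GabeO}]\label{prop:E}
Let $X$ be second countable, and consider separable algebras over $X$.
\begin{enumerate}
\item[(i)] Ideal-related $E$-theory is a triangulated category in which extensions give exact triangles. A morphism is invertible if it is invertible in $E$-theory over each open set.
\item[(ii)] The map $KK(X;S,B)\to E(X;S,B)$ is bijective if $S,B$ are nuclear and $S$ is continuous \cite[Theorem~6.2]{GabeL}, or if $S$ is nuclear and $X$ is finite \cite[Theorem~5.5]{DM}.
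\item[(iii)] $KK(X;S,B)$ is the group of equivariant Kasparov modules modulo operator homotopy and degenerate modules. For stable $B$, each class is given by an equivariant Cuntz pair \cite[Section~12]{GabeO}.
\end{enumerate}
\end{proposition}

\section{Rank maps of ASH algebras}\label{sec:rank}

Let $S$ be separable and subhomogeneous. For a self-adjoint matrix $a$ over $S$ and a finite-dimensional representation $\omega$, put $\hat a(\omega)=\operatorname{Tr}\omega(a)$. The representations on $\mathbb C^k$ form a compact space, on which $\hat p$ is locally constant for each projection $p$. If $\omega_i\to\omega$ in the spectrum of $S$, then after conjugation a subsequence converges to a representation containing $\omega$.

If $S\subseteq A$ and $p,q$ are projections over $S$, then
\begin{equation}\label{eq:ranks}
\hat p\le\hat q\quad\Longrightarrow\quad\tau(p)\le\tau(q)\ \text{ for every functional $\tau$ on $V(A)$}.
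\end{equation}
Indeed, $p$ lies in the ideal generated by $q$. If $\tau(q)<\infty$, then on the corner of $p\oplus q$ the functional $\tau$ is a bounded trace, hence a limit of positive combinations of irreducible characters.

\begin{lemma}\label{lem:step}
Let $A$ be separable and of real rank zero, with a filtration by unital algebras $S_n$. Let $\Pp$ be a finite set of projections over $S=S_n$, and let $\Lambda$ be the finite set of vectors $\rk(\omega)=(\hat p(\omega))_{p\in\Pp}$, with $\omega$ an irreducible representation of $S$. Given $\eps>0$, there are $m>n$ and positive rational combinations $x_\nu$ $(\nu\in\Lambda)$ of projections over $S_m$ such that, for every irreducible representation $\omega$ of $S_m$,
\[
\rk(\omega)=\sum_{\nu\in\Lambda}h_\nu\,\nu\quad\text{for some numbers $h_\nu$ with}\quad(1-\eps)\hat x_\nu(\omega)\le h_\nu\le(1+\eps)\hat x_\nu(\omega).
\]
\end{lemma}
\begin{proof}
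We first find continuous coefficients. Let $U_\nu$ be the set of irreducible representations $\omega$ of $S$ such that $\rk(\omega)-c\nu$ lies in the cone spanned by $\Lambda$ for some $c>0$. It is open by the remarks above; let $K_\nu$ be the corresponding ideal.

If $\omega_0=\bigoplus_i\omega_i$ with $\omega_i$ irreducible, then $\rk(\omega)=\sum_i\rk(\omega_i)$ for $\omega$ near $\omega_0$, and $\omega_i\in U_{\rk(\omega_i)}$. By compactness there are therefore elements $b_\nu$, each a finite sum of cutdowns $(b-\delta)_+$ with $b\in(K_\nu)_+$ and $\delta>0$, such that the polytope
\[
\Pi(\tau)=\Big\{h\in\R^\Lambda:0\le h_\nu\le\tau(b_\nu),\ \sum_\nu h_\nu\nu=(\tau(p))_{p\in\Pp}\Big\}
\]
is nonempty for every irreducible character $\tau$, and hence for every $\tau\in T(S)$. The map $\Pi$ has convex graph, and it is continuous by Hoffman's bound \cite{Hof}. Since $T(S)$ is a Choquet simplex, Lazar's theorem \cite{Laz} gives a continuous affine selection. By \cite{CP} its coordinates have the form $\hat a_\nu$ with $a_\nu\in S_{\mathrm{sa}}$. Thus $0\le\hat a_\nu\le\hat b_\nu$ and $\rk=\sum_\nu\hat a_\nu\nu$.

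We next make each coefficient comparable to the rank of a projection. For nonempty $T\subseteq\Lambda$, let $L_T$ be the ideal of $S$ with spectrum $\{\omega:\hat a_\mu(\omega)>0\text{ for all }\mu\in T\}$. Write $\sum_{\mu\in T}\mu=\sum_\nu c^T_\nu\nu$, with $c^T\ge0$ of maximal support. Then $K_\nu\subseteq\sum\{L_T:c^T_\nu>0\}$.

By real rank zero there are $m>n$ and projections $e_T$ over the ideal of $S_m$ generated by $L_T$ such that $\hat b_\nu$ is dominated on $S_m$ by a multiple of $\hat f_\nu$, where $f_\nu=\bigoplus\{e_T:c^T_\nu>0\}$. By compactness, $\hat e_T$ is dominated by a multiple of $\hat a_\mu$ for each $\mu\in T$. For small $\eta>0$ put
\[
h_\nu=\hat a_\nu+\eta\sum_T\big(c^T_\nu-1_T(\nu)\big)\hat e_T .
\]
Then $\rk=\sum_\nu h_\nu\nu$ on $S_m$, and $c\hat f_\nu\le h_\nu\le C\hat f_\nu$ for constants $c,C>0$.

Tracial states of the corner of $f_\nu$ extend to uniformly bounded traces on $S_m$, and $h_\nu$ has the same value on all extensions. So $h_\nu$ is a strictly positive continuous affine function on these tracial states. By \cite{CP} it is represented by a positive invertible element of the corner. Approximate that element by a positive rational combination of projections under $f_\nu$, and enlarge $m$.
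\end{proof}

\begin{proposition}\label{prop:nec}
Every separable ASH algebra of real rank zero has a rank map.
\end{proposition}
\begin{proof}
Cutting by an approximate unit of projections, we may assume that the stages are unital. Apply Lemma~\ref{lem:step} repeatedly with $\eps=1/n$, passing to a subsequence of stages. Choose the sets $\Pp_n$ to increase and exhaust $V(A)$, with $\Pp_{n+1}$ containing the projections occurring in the $x_\nu$, $\nu\in\Lambda_n$.

Let $\lambda_n\colon\Pp_n\to\Q_+^{\Lambda_n}$ record the ranks. For each member of $\Lambda_{n+1}$ choose a vector $h$ as in the lemma. It can be taken rational, since the constraints are rational. These vectors are the rows of a positive matrix $M_n$ with
\[
M_n\lambda_n=\lambda_{n+1}\ \text{ on }\Pp_n,\qquad(1-\tfrac1n)\lambda_{n+1}(x_\nu)\le M_n\delta_\nu\le(1+\tfrac1n)\lambda_{n+1}(x_\nu).
\]
Put $G=\varinjlim(\Q^{\Lambda_n},M_n)$. Each relation in $V(A)$ holds in some stage, so the $\lambda_n$ define an additive map $\lambda\colon V(A)\to G^+$. The displayed inequalities give (R2), and \eqref{eq:ranks} gives (R1).
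\end{proof}

\section{Approximate morphisms}\label{sec:approx}

From here to the end of Section~\ref{sec:ASH}, unless stated otherwise, $A$ is \emph{stable and satisfies the hypotheses and condition} (iii) \emph{of Theorem~\ref{thm:A}}, and $X=\Prim(A)$. Domains of maps are separable and nuclear.

Write $[B_n]=\prod B_n/\bigoplus B_n$, and $B_\infty$ when $B_n=B$. A homomorphism into $[B_n]$ is represented by a sequence of completely positive contractions. An \emph{intertwiner} from $\varphi\colon S\to[B_n]$ to $\psi\colon S\to[B_n]$ is an element $x$ with $x\varphi(a)=\psi(a)x$ for all $a$. It is identified with $0$ if $x\varphi(S)=0$. We write $\varphi\precsim\psi$ if there is an isometric intertwiner, and $\varphi\sim\psi$ if there is a unitary one. The relation $\varphi\precsim\psi$ holds exactly when $x^*\psi(\cdot)x=\varphi$ for a contraction $x$.

By a diagonal argument, both relations can be checked on finite sets up to small errors. For stable $B_n$, the first means that $\psi\sim\varphi\oplus\chi$ for some $\chi$, and the second is unitary equivalence \cite[Proposition~3.10]{Gabe2}. The same applies to ultraproducts. For a sequence $m=(m_n)$ of integers, or $m=\infty$, we put $\varphi^m=(\varphi_n^{\oplus m_n})$.

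\begin{lemma}\label{lem:absorb}
If $\varphi(a)$ lies in the ideal generated by $\psi(a)$ for every $a\in S_+$, then $\varphi\precsim\psi^m$ for some sequence $m$. If $S$ has real rank zero, it suffices to check projections.
\end{lemma}
\begin{proof}
By the Kirchberg--R{\o}rdam separation theorem \cite[Theorem~3.3]{Gabe2}, $\varphi$ is a pointwise limit of maps $x^*\psi^{\oplus k}(\cdot)x$. Cutting by an approximate unit of $S$ makes the columns $x$ contractive. Now diagonalize.
\end{proof}

The next lemma is a version of the comparison results in \cite{RT}.

\begin{lemma}\label{lem:compare}
Let the $B_n$ be stable and $\Zs$-stable, and let $\varphi,\psi\colon A\to[B_n]$ satisfy $\varphi(p)^{\oplus3}\precsim\psi(p)$ for all projections $p$. Then $\varphi\precsim\psi$. The same holds for ultraproducts.
\end{lemma}
\begin{proof}
Let $e\in A$ be a projection and let $\F\subseteq eAe$ be finite, with $e\in\F$. The algebra $eAe$ has real rank zero and nuclear dimension at most one \cite{OAI}. By \cite[Theorem~3.2]{JW} there are finite-dimensional subalgebras $C_0,C_1$ and positive elements $h_0,h_1$ with sum $e$, almost commuting with $\F$, such that $h_i\F$ is almost contained in $C_i$.

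Choose partial isometries $v_i$ with $v_i^*\psi(c)v_i=\varphi(c)^{\oplus3}$ for $c\in C_i$. The column $x$ with entries $\psi(h_i^{1/2})v_i$ is almost contractive, and $x^*\psi(a)^{\oplus2}x$ is close to $\varphi(a)^{\oplus3}$ on $\F$. Hence $\varphi^{\oplus3}\precsim\psi^{\oplus2}$.

This is a comparison of projections over a separable unital algebra $C$ of self-intertwiners of $\varphi\oplus\psi$. Since the $B_n$ are $\Zs$-stable, the inclusion of $C$ extends to a homomorphism from $C\otimes\Zs$ to the self-intertwiners. Almost unperforation of $V(C\otimes\Zs)$ finishes the proof.
\end{proof}

\begin{definition}
Let $S,B$ be separable algebras over $X$. A \emph{representation} of $S$ over $B$ is a homomorphism $\Phi\colon S\to[\mathcal L(\Hh_n)]$, where the $\Hh_n$ are countably generated Hilbert $B$-modules, such that each element of $\Phi(S(I))$ is represented by operators with range in $\Hh_nB(I)$. An intertwiner is \emph{compact} if it is represented by compact module maps. Let $\cc(\Phi)$ be the algebra of compact self-intertwiners of $\Phi$, and put
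\[
\KK(S,B)=\varinjlim_\Phi K_0(\cc(\Phi)).
\]
The limit is over the directed preorder $\precsim$; any two isometric intertwiners induce the same map on $K_0$.

An \emph{approximate morphism} $\varphi\colon S\rightsquigarrow B$ is a homomorphism $S\to B_\infty$ which maps each $S(I)$ into $B(I)_\infty$. It is a representation with $\cc(\varphi)$ unital, and the unit defines a class $[\varphi]\in\KK(S,B)$.
\end{definition}

The group $\KK(S,B)$ is an approximate form of the Paschke dual. It is functorial in $B$ by tensor products of modules. By the definition of $K_0$, we have $[\varphi]=[\psi]$ exactly when there are a representation $\Omega$ and a unitary intertwiner $\varphi\oplus\Omega\to\psi\oplus\Omega$ which differs from $0\oplus1$ by a compact one. Such witnesses can be diagonalized.

There is a homomorphism
\[
KK(X;S,B)\to\KK(S,B),\qquad\alpha\mapsto\langle\alpha\rangle,
\]
natural in $B$, with $\langle f\rangle=[f]$ for equivariant homomorphisms $f$. To define it, regard a Kasparov module $(\Hh,\Phi,T)$ as a constant representation, and let $h=(h_n)$ be an even approximate unit of $\K(\Hh)$, quasicentral for $\Phi$ and $T$. Then $(1-h)T$ intertwines the two graded parts of $\Phi$ and is unitary modulo $\cc(\Phi)$. Its index in $K_0(\cc(\Phi))$ does not depend on $h$, is invariant under operator homotopy, and vanishes for degenerate modules. So Proposition~\ref{prop:E}(iii) applies. Independence of $h$ also shows that $\langle\alpha\rangle$ is invariant under reindexing.

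\begin{definition}
Let $S$ be continuous. An approximate morphism $\eta\colon S\rightsquigarrow B$ is \emph{full} if, for every $a\in S_+$ and compact $I\subseteq I_a$, there is $\delta>0$ such that the ideal generated by $(\eta_n(a)-\delta)_+$ contains $B(I)$ for all large $n$.
\end{definition}

\begin{lemma}\label{lem:finite}
Let $B$ be stable with full projections, and let $\eta\colon S\rightsquigarrow B$ be full. Every element of $\KK(S,B)$ has the form $[\varphi]-[\eta^m]$ for an approximate morphism $\varphi$ and a sequence $m$ of integers. If $[\varphi]=[\psi]$, then $\varphi\oplus\eta^m\sim\psi\oplus\eta^m$ for some such $m$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a representation, $a\in S_+$ and $\eps>0$. Then $(a-\eps)_+\in S(I)$ for a compact $I\subseteq I_a$, so $\Phi((a-\eps)_+)$ is represented by positive operators $T_n$ with range in $\Hh_nB(I)$. Let $q$ be a full projection of $B(I)$. Kasparov's stabilization theorem gives adjointable isometries $W_n\colon\Hh_nB(I)\to\ell^2(qB)$, and $W_nT_n^{1/2}\colon\Hh_n\to\ell^2(B)$ is adjointable.

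For large $n$, the projection $q^{\oplus\infty}$ is equivalent to one on which $f(\eta_n(a))^{\oplus\infty}$ acts as the identity, where $f(t)=\min(t/\delta,1)$. Hence $\Phi(a)$ lies in the ideal generated by $\eta^\infty(a)$, and $\Phi\precsim\eta^\infty$ by Lemma~\ref{lem:absorb}. Both claims follow, because $\cc(\eta^\infty)$ is the directed union of its unital corners $\cc(\eta^m)$.
\end{proof}

The \emph{composite} $\theta\psi$ of approximate morphisms is $(\theta_{k(n)}\psi_n)$, where $k(n)$ grows sufficiently fast. Each assertion about composites is meant to hold for all sequences $k$ which dominate some fixed sequence. With this convention, composition preserves $\sim$, direct sums and fullness. Equalities in $\KK$ can be precomposed with approximate morphisms, by reindexing the witness. When Lemma~\ref{lem:finite} applies, they can also be postcomposed.

\begin{lemma}\label{lem:product}
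Let $B$ be stable. Suppose that $\langle\alpha\rangle=[\psi_+]-[\psi_-]$ in $\KK(R,S)$ and $\langle\beta\rangle=[\theta_+]-[\theta_-]$ in $\KK(S,B)$. Then
\[
\langle\beta\alpha\rangle=[\theta_+\psi_+]-[\theta_+\psi_-]-[\theta_-\psi_+]+[\theta_-\psi_-].
\]
\end{lemma}
\begin{proof}
A Cuntz pair for $\beta$ gives an extension $0\to B\xrightarrow{i}B^+\xrightarrow{q}S\to0$ over $X$, with two splittings $\beta_\pm$ such that $i\beta=\beta_+-\beta_-$ in $KK(X;S,B^+)$. Hence $[i\theta_+]-[i\theta_-]=[\beta_+]-[\beta_-]$. Precomposing with $\psi_\pm$ and using naturality, we obtain the formula after applying $i_*$. It remains to show that $i_*\colon\KK(R,B)\to\KK(R,B^+)$ is injective.

For a representation $\Psi$ over $B^+$, let $\Psi_B$ be its restriction to the modules $\Hh_nB$. The sequence
\[
0\to\cc(\Psi_B)\to\cc(\Psi)\to\cc(q_*\Psi)\to0
\]
is exact. To see this, multiply lifts by $1-h$, where $h\in[\K(\Hh_nB)]$ comes from quasicentral approximate units. An element killed by $i_*$ is therefore a boundary $\partial y$, with $y\in K_1(\cc(q_*\Psi))$ for some $\Psi$. After replacing $\Psi$ by $\Psi\oplus(\beta_-q)_*\Psi$, we can move $y$ to the second summand, where it lifts. So $\partial y$ vanishes in $\KK(R,B)$.
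\end{proof}

\section{An AF embedding}\label{sec:AF}

Fix a rank map $\lambda\colon V(A)\to G^+$, and let $D$ be the stable AF algebra with $K_0(D)=G$ \cite{EHS}. By (R1) and (R2), $\lambda$ identifies the ideal lattices of $A$ and $D$, so $D$ is continuous over $X$. Since $G$ is rational, $D$ is a limit of finite direct sums of copies of $\UQ\otimes\K$.

\begin{proposition}\label{prop:unique}
If $\varphi,\psi\colon A\to D_\infty$ induce the same map on $V(A)$, then $\varphi\sim\psi$.
\end{proposition}
\begin{proof}
Represent $\varphi_n,\psi_n$ in finite sums of copies of $\UQ\otimes\K$, taken so far out that the ranks of more and more projections agree. If the claim fails on some finite set, then for infinitely many $n$ it fails in one summand. So it suffices to treat homomorphisms into an ultrapower $E$ of $\UQ\otimes\K$.

We first show that, on each finite set, $\varphi\oplus\varphi^{\oplus k}$ and $\psi\oplus\varphi^{\oplus k}$ are almost equivalent for some integer $k$. Choose a separable subalgebra $E'\subseteq E$ which contains both ranges and in which the maps on $V(A)$ still agree. We may arrange that, like $E$, it has real rank zero and stable rank one, its $K_0$-group is a totally ordered rational vector space, and its corners have connected unitary groups. Its subquotients then have trivial $K_1$ and divisible $K_0$, and inclusions of ideals are injective on $K_0$. Stabilize $E'$.

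Let $0=E_0\subseteq\dots\subseteq E_r=E'$ be ideals, and put $J_j=\varphi^{-1}(E_j)=\psi^{-1}(E_j)$. After dividing by $J_0$, both $A$ and $E'$ are algebras over a finite chain $P$. We claim that a class in $KK(P;A,E_j)$ which induces zero on $K_0(A)$ is zero. Its image over the quotient $E_j/E_{j-1}$ lies in
\[
KK(A/J_{j-1},E_j/E_{j-1})=\operatorname{Hom}\big(K_0(A/J_{j-1}),K_0(E_j/E_{j-1})\big),
\]
by the UCT, and it vanishes because $K_0(A)\to K_0(A/J_{j-1})$ is onto. By Proposition~\ref{prop:E} the class comes from one in $KK(P;A,E_{j-1})$, which again induces zero on $K_0(A)$. The claim follows by induction.

Thus $[\varphi]=[\psi]$ in the group $\KK$ formed over $P$. Let the chains include more and more of the ideals generated by the projections $\varphi(p)$, and diagonalize the witnesses. We obtain a witness $\Omega$ such that each $\Omega(p)$ has range over the ideal generated by $\varphi(p)$. The proof of Lemma~\ref{lem:finite} gives $\Omega\oplus\psi\precsim\varphi^\infty$, and then $\varphi\oplus\varphi^m\sim\psi\oplus\varphi^m$ in $E'_\infty$. This is the stable statement.

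For $t\in\Q_{>0}$ let $t\varphi=\varphi\otimes e$, where $e\in\UQ\otimes\K$ is a projection of trace $t$. By Lemma~\ref{lem:compare} we can split $\frac13\varphi$ off both $\varphi$ and $\psi$, then $\frac29\varphi$ off both remainders, and so on. A diagonal argument gives
\[
\varphi\sim\varphi'\oplus\mu,\qquad\psi\sim\psi'\oplus\mu,\qquad V(\varphi')=V(\psi'),\qquad(\varphi')^{\oplus k}\precsim\mu\quad(k\ge1).
\]
The stable statement for $\varphi'$ and $\psi'$ now gives $\varphi\sim\psi$.
\end{proof}

We turn to existence. Below, finite sets $\F$ consist of contractions. A completely positive contraction $\Phi$ is \emph{$(\F,\eps)$-multiplicative} if $\|\Phi(ab)-\Phi(a)\Phi(b)\|<\eps$ for $a,b\in\F$. For an ideal $J$, let $\Gamma_J$ be a representation of $A$ on a separable Hilbert space $\Hh$ which has kernel $J$, infinite multiplicity and a nonzero null space.

Consider two homomorphisms from $A$ to an ultrapower of $\mathcal B(\Hh)$, each represented by infinite repeats of maps with nonzero null space. If they have the same kernel, they are unitarily equivalent. Indeed, by Lemma~\ref{lem:absorb} their unitizations contain each other, and an infinite repeat absorbs its summands. Since $V(A)$ is countable and kernels are determined by projections, we obtain:
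\begin{enumerate}
\item[($*$)] For all $\F$ and $\delta>0$ there is a finite set $\Pp$ of projections such that, if $J\cap\Pp=J'\cap\Pp$, then $\Gamma_J$ is within $\delta$ of a unitary conjugate of $\Gamma_{J'}$ on $\F\cup\F^2$.
\end{enumerate}

The next lemma follows the method of Spielberg and of Brown and Dadarlat \cite{Sp,NBD}. It applies equally to the quotients of $A$.

\begin{lemma}\label{lem:gap}
Let $J\ne0$ be a compact ideal of $A$ with a faithful densely finite trace $\tau$. Let $W\subseteq K_0(A)\otimes\Q$ be spanned by projections $p_1,\dots,p_k\in J$. Given $\F\supseteq\{p_j\}$ and small $\eps>0$, there are $(\F,\eps)$-multiplicative maps $\Psi_1,\dots,\Psi_r\colon A\to\mathcal B(\Hh)$ such that
\begin{enumerate}
\item[(i)] each $\Psi_i-\Gamma_J$ has compact values, and $\bigoplus_i\Psi_i$ is isometric on $\F$ up to $\eps$;
\item[(ii)] the ranks of the almost projections $\Psi_i(p_j)$ define $r$ functionals on $W$ which span $W^*$, and $\tau$ is a strictly positive combination of them.
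\end{enumerate}
\end{lemma}
\begin{proof}
By (T), $\tau$ is defined on the image $K$ of $K_0(J)\otimes\Q$ in $K_0(A)\otimes\Q$. Let $e$ be a full projection of $J$. Let $C$ be the simple, unital, monotracial AF algebra whose $K_0$-group is $K$, strictly ordered by $\tau$, with unit $[e]$. The algebra $eJe$ is nuclear, satisfies the UCT and has a faithful trace. Since $K$ is divisible, Schafhauser's theorem \cite[Theorem~D]{Sch} gives a unital, trace-preserving embedding $eJe\to C$ which induces the natural map to $K$.

Stabilize this embedding and extend it to $\Pi\colon A\to\mathcal M(C\otimes\K)$. The resulting extension of $A/J$ has a class in
\[
\operatorname{Ext}(A/J,C)=\operatorname{Hom}(K_1(A/J),K),
\]
namely the composite of $\delta_1$ with $K_0(J)\to K$. This is zero. By Kasparov's absorption theorem, a unitary conjugate $\Pi'$ of $\Pi\oplus(1\otimes\Gamma_J)$ agrees with $1\otimes\Gamma_J$ modulo $C\otimes\K$.

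Let $\gamma_1,\dots,\gamma_r$ be the matrix components of a conditional expectation onto a large stage of $C$, and put $\Psi_i=(\gamma_i\otimes\id)\Pi'$. Then (i) holds. The functionals in (ii) are the coordinates of the $K_0$-group of that stage, which gives (ii).
\end{proof}

The interpolation in the next proof adapts Voiculescu's homotopy argument \cite{Voi}.

\begin{lemma}\label{lem:QD}
Every quotient of $A$ is quasidiagonal.
\end{lemma}
\begin{proof}
We treat $A$; the proof for quotients is identical. Fix $\F$ and $\eps\in(0,1)$, put $\delta=\eps/5$, and take $\Pp$ from ($*$). Choose a maximal chain of ideals. For each nonzero $p\in\Pp$, it has a largest member not containing $p$ and a least member containing $p$, and their quotient is simple. So there are ideals $0=J_0\subseteq\dots\subseteq J_N=A$ such that, for each $i$, either $J_i\cap\Pp=J_{i+1}\cap\Pp$ or $J_{i+1}/J_i$ is simple. In the second case the subquotient is stably finite by (T), and so has a faithful trace.

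In both cases there is a completely positive contraction $\Psi$ such that $\Psi-\Gamma_{J_{i+1}}$ has compact values and, after a unitary identification, $d=\Psi^{\oplus\infty}-\Gamma_{J_i}$ has norm at most $\delta$ on $\F\cup\F^2$. In the first case take $\Psi=\Gamma_{J_{i+1}}$. In the second, apply Lemma~\ref{lem:gap}(i) to $A/J_i$ with increasing accuracy, and use the observation preceding ($*$).

We construct inductively $(\F,\eps)$-multiplicative maps $\Phi_i$ such that $\Phi_i-\Gamma_{J_i}$ has compact values and $\|\Phi_i(a)\|>\|a\|-\eps$ on $\F$. Take $\Phi_0=\Gamma_0$. Given $\Phi_i$, let $h$ run through a quasicentral approximate unit of $\K$, and put
\[
\Phi'=h^{1/2}\Phi_ih^{1/2}+(1-h)^{1/2}\Psi^{\oplus\infty}(1-h)^{1/2}.
\]
Then $\Phi'-\Phi_i-(1-h)d\to0$ pointwise in norm. Asymptotically, each multiplicative defect of $\Phi'$ on $\F$ is the corresponding defect of $\Phi_i$, a fixed compact operator, plus $1-h$ times an operator of norm at most $4\delta$. These terms are asymptotically orthogonal. So the errors do not add, and $\Phi'$ is $(\F,\eps)$-multiplicative for large $h$. The norm condition persists by strong convergence.

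Since $\Phi'-\Psi^{\oplus\infty}$ has compact values, compressing $\Phi'$ to a large finite number of the copies of $\Psi$ gives $\Phi_{i+1}$. Finally, $\Phi_N$ has compact values, and a finite-rank compression verifies Voiculescu's criterion \cite{Voi}.
\end{proof}

\begin{proposition}\label{prop:rho}
There is an embedding $\rho\colon A\to D$ which induces $\lambda$.
\end{proposition}
\begin{proof}
Let $p_1,\dots,p_k$ be projections whose classes form a basis of a subspace $W$ of $K_0(A)\otimes\Q$. Fix $\F\supseteq\{p_j\}$ and $\eps<1/10$. An $(\F,\eps)$-multiplicative map into a matrix algebra defines an element of $W^*$, by the ranks of the images of the $p_j$. Let $\mathcal C$ be the rational cone generated by these elements. Each member of $\mathcal C$ is realized by an $(\F,\eps)$-multiplicative map into $\UQ\otimes\K$.

Write $G=\varinjlim\Q^{r_n}$, and lift $\lambda|_W$ to one of the terms. We claim that for some large $n$ all its coordinates lie in $\mathcal C$. Otherwise, an ultralimit of coordinates gives a linear map $\mu$ from $K_0(A)\otimes\Q$ to an ultrapower ${}^*\Q$, nonnegative on projections, with $\mu|_W\notin{}^*\mathcal C$.

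For a convex subgroup $\Delta\subseteq{}^*\Q$, let $J_\Delta$ be the ideal whose projections are those with $\mu(p)\in\Delta$. Let $W_\Delta$ be the intersection of $W$ with the image of $K_0(J_\Delta)\otimes\Q$. We prove the following by induction on $\dim W/W_\Delta$; the case $\Delta=0$ is the desired contradiction.
\begin{quote}
If $\nu\colon W\to{}^*\Q$ is linear, vanishes on $W_\Delta$, and agrees with $\mu$ modulo $\Delta$, then $\nu\in{}^*\mathcal C$.
\end{quote}
This is trivial if $W_\Delta=W$. Otherwise, by continuity of $K_0$, we may enlarge $\Delta$ so that $W_{\Delta'}\supsetneq W_\Delta$ for all $\Delta'\supsetneq\Delta$. Let $\Delta'$ be generated by some $t>\Delta$. Then $\nu/t$ is finite on $W_{\Delta'}$, and its standard part is a real functional $\tau$ on $W_{\Delta'}/W_\Delta$. Let $\mathcal C'$ be the set of restrictions to this space of members of $\mathcal C$ which vanish on $W_\Delta$. We show that, for a suitable $t$, the functional $\tau$ is interior to the real cone spanned by $\mathcal C'$.

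Suppose first that $\Delta$ has an immediate successor, and let $\Delta'$ be that successor. The standard part of $\mu/t$ is then a faithful trace on $J_{\Delta'}/J_\Delta$ which induces $\tau$. Apply Lemma~\ref{lem:gap} to $A/J_\Delta$ and a compact ideal $J/J_\Delta\subseteq J_{\Delta'}/J_\Delta$ whose $K_0$-group carries $W_{\Delta'}/W_\Delta$. Choose the accuracy so that ranks respect the finitely many relations in $K_0$ involved. By Lemma~\ref{lem:QD} we can compress the maps $\Psi_i$ by large finite-rank projections almost commuting with $\Gamma_J$. Lemma~\ref{lem:gap}(ii) then says that $\tau$ is interior.

Suppose that $\Delta$ has no immediate successor. By ($*$) we can choose $t$ so that $\Gamma=\Gamma_{J_\Delta}$ is within $\eps/5$ of a conjugate $\Gamma'$ of $\Gamma_{J_{\Delta'}}$ on $\F\cup\F^2$. Let $\xi\in\operatorname{Hom}(K_0(A/J_\Delta),\Q)$. By the UCT and absorption, $\xi$ is given by a Cuntz pair $(\Pi,1\otimes\Gamma)$ into $\mathcal M(\UQ\otimes\K)$. Apply the expectation onto a large matrix subalgebra $M_l\subseteq\UQ$, and replace $\Gamma,\Gamma'$ by their $l$-fold multiples. We obtain a very nearly multiplicative map $\Phi$ such that $\Phi-\Gamma$ has compact values and $(\Phi(p_j),\Gamma(p_j))$ has relative index $l\xi[p_j]$.

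Let $P$ be a large finite-rank projection almost commuting with $\Gamma'$. Then $P\Phi P$ is $(\F,\eps)$-multiplicative. Deleting the off-diagonal parts of $\Phi(p_j)$ and $\Gamma(p_j)$ with respect to $P$ does not change their relative index. So the functional of $P\Phi P$ is $l\xi$ plus that of $P\Gamma P$. The latter equals the functional of $P\Gamma'P$, which vanishes on $W_{\Delta'}$. Thus $\mathcal C'$ contains every rational functional, and again $\tau$ is interior.

In both cases there are $r_i\in\mathcal C$ and $0\le t_i\in\Delta'$ such that $\nu-\sum_it_ir_i$ vanishes on $W_{\Delta'}$. The induction hypothesis for $\Delta'$ applies to this difference, and the claim is proved.

Letting $W$ and $\F$ grow and $\eps\to0$, we obtain a homomorphism $A\to D_\infty$ which induces $\lambda$. By Proposition~\ref{prop:unique} it is unitarily equivalent to each of its reindexings. It is therefore equivalent to a homomorphism $\rho\colon A\to D$ \cite[Theorem~4.3]{Gabe2}. By (R1), $\rho$ is injective.
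\end{proof}

The map $\rho$ is equivariant and full. Most of $\id_A$ factors through it, in the following sense.

\begin{lemma}\label{lem:shrink}
For every $\delta>0$ there are $c>0$ and approximate morphisms $\sigma\colon D\rightsquigarrow A$, $\chi\colon A\rightsquigarrow A$ and $\chi'\colon D\rightsquigarrow D$ such that
\[
\chi\oplus\sigma\rho\sim\id_A,\qquad\rho\chi\sim\chi'\rho,\qquad c[e]\le[\chi'(e)]=[e]-[\rho\sigma(e)]\le\delta[e]
\]
for every projection $e\in D$.
\end{lemma}
\begin{proof}
Start with $\sigma_0=0$ and $\chi_0=\id_A$. Suppose that $\chi_k\oplus\sigma_k\rho\sim\id_A$, and that $d_k(g)=g-(\rho\sigma_k)_*g$ lies between $(3/4)^kg$ and $(4/5)^kg$ for all $g\in G^+$. Applying (R2) and (P2) to the minimal projections of larger and larger stages of $D$, we find $\sigma'\colon D\rightsquigarrow A$ with $d_k/5\le(\rho\sigma')_*\le d_k/4$.

By (R1) and (P2), $\sigma'\rho(p)^{\oplus3}\precsim\chi_k(p)$ for all projections $p$. Lemma~\ref{lem:compare} gives $\chi_k\sim\chi_{k+1}\oplus\sigma'\rho$, and we put $\sigma_{k+1}=\sigma_k\oplus\sigma'$. Stop when $(4/5)^k\le\delta$, and let $\chi'$ induce $d_k$. Then $\rho\chi_k\sim\chi'\rho$ by Proposition~\ref{prop:unique}.
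\end{proof}

\section{A three-dimensional model}\label{sec:model}

We resolve $A$ by AF algebras in $E(X)$. A \emph{distributive family} is a countable abelian group $H=H(A)$ with subgroups $H(I)$, such that $I\mapsto H(I)$ preserves arbitrary sums and finite intersections, and each $H/H(I)$ is torsion-free.

\begin{lemma}\label{lem:DH}
For a distributive family $H$, the group $G\oplus H$ with cone $\{(g,h):g\in G^+,\ h\in H(I_g)\}$ is a dimension group. The corresponding stable AF algebra $D_H$ has primitive ideal space $X$, and $K_0(D_H(I))=G(I)\oplus H(I)$, where $G(I)=K_0(D(I))$.
\end{lemma}
\begin{proof}
Unperforation follows from torsion-freeness, and the order ideal generated by a positive element $(g,h)$ is $G(I_g)\oplus H(I_g)$. It remains to prove refinement. Let $(g_1,h_1)+(g_2,h_2)=(g_1',h_1')+(g_2',h_2')$ in the cone, with ideals $I_i$ and $I_j'$.

Write $h_i=h_{i1}+h_{i2}$ with $h_{ij}\in H(I_i\cap I_j')$. The error $h_1'-h_{11}-h_{21}$ lies in $H(I_1'\cap I_2')=\sum_iH(I_i\cap I_1'\cap I_2')$, so we can also arrange that $h_j'=h_{1j}+h_{2j}$. Choose $l_{ij}\in G(I_i\cap I_j')^+$ with $h_{ij}\in H(I_{l_{ij}})$. After scaling, $l_{i1}+l_{i2}\le g_i$ and $l_{1j}+l_{2j}\le g_j'$. Refine the differences in $G^+$ and add the $l_{ij}$ back. This gives $g_{ij}$ for which the $(g_{ij},h_{ij})$ form a refinement.
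\end{proof}

\begin{lemma}\label{lem:cover}
Let $N$ be a separable algebra over $X$.
\begin{enumerate}
\item[(i)] Every natural family of maps $K_0(D_H(I))\to K_0(N(I))$ is induced by an element of $E(X;D_H,N)$.
\item[(ii)] Suppose that $K_0(N(I))\to K_0(N(I)/N(J))$ is onto whenever $J\subseteq I$. Then for some $H$ there is $f\in E(X;D_H,N)$ which, for each $I$, is onto $K_0(N(I))$ and vanishes on $G(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Homotopy classes of homomorphisms $C_0(\R)\to C_0(\R)\otimes N(I)\otimes\K$ form the group $K_0(N(I))$. For each summand of a stage $F_n$ of $D_H$, with minimal projection $e$, choose such a homomorphism over $I_e$ representing the image of $[e]$. This gives equivariant homomorphisms on the suspensions of the $F_n$, compatible up to equivariant homotopy. Concatenating the homotopies gives the required asymptotic morphism.

(ii) By hypothesis, $K_0(N(I+J))$ is the sum of the images of $K_0(N(I))$ and $K_0(N(J))$. Let $\Lambda_0$ be the set of pairs $(I,x)$ with $I\ne0$ compact and $x\in K_0(N(I))$. List all pairs $(J_n,J_n')$ of compact ideals, each infinitely often.

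Obtain the labelled set $\Lambda_{n+1}$ from $\Lambda_n$ as follows. A label $(I,x)$ with $I\subseteq J_n+J_n'$ is replaced by two labels $(I',x')$ and $(I'',x'')$, where $I'\subseteq J_n$ and $I''\subseteq J_n'$ are compact, $I=I'+I''$ and $x=x'+x''$. Labels with zero ideal are dropped, and all other labels are kept. Sending each label to the sum of its successors, put $H=\varinjlim\Z^{(\Lambda_n)}$. Let $H(J)$ be generated by the labels with $I\subseteq J$. Intersections and torsion-freeness can be checked in each $\Z^{(\Lambda_n)}$, and sums are preserved by construction. The labels define natural surjections $H(J)\to K_0(N(J))$, and (i) applies.
\end{proof}

A \emph{$d$-model} is a stable continuous algebra over $X$ which has full projections and a filtration of topological dimension at most $d$. Thus $D$ is a $0$-model.

\begin{lemma}\label{lem:fibre}
Let $Y$ be a $d$-model, let $P=D_H$, and let $\xi\in E(X;P,Y)$. Suppose that each compact $I$ is generated by a projection $p\in P$ with $\xi_*[p]=0$ in $K_0(Y(I))$. Then the homotopy fibre of $\xi$ is represented by a $(d+1)$-model $Y'$ and a homomorphism $q\colon Y'\to P$ which maps stages into stages.
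\end{lemma}
\begin{proof}
There is an equivariant representation $\Omega$ of $P$ on a Hilbert $Y$-module such that the range of $\Omega(e)$ is isomorphic to $\ell^2(Y(I_e))$ for each projection $e$. It is constructed stage by stage, using $\ell^2(Y(I))\oplus\ell^2(Y(J))\cong\ell^2(Y(I+J))$. Represent $\xi$ by an equivariant Cuntz pair, and add $\Omega$ and a zero representation on $\ell^2(Y)$ to both members. We obtain an extension
\[
0\to Y\to Y^+\xrightarrow{q}P\to0
\]
of continuous algebras over $X$, with two splittings $\varphi_0,\varphi_1$ whose difference is $\xi$. Each $\varphi_i(e)$ is full in $Y^+(I_e)$. Since $Y$ has full projections, each $\ell^2(Y(I))$ is a direct sum of finitely generated projective modules. So for each stage $F_n$ of $P$, the algebra $Y$ has an approximate unit of projections commuting with $\varphi_0(F_n)$.

We first filter $Y^+$. Choose an increasing approximate unit of projections $e_n$, in stages $Y_{k_n}$, such that $e_n$ very nearly commutes with $\varphi_0(F_n)$. Perturb the compressions of $\varphi_0$ to homomorphisms
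\[
\mu_n\colon F_n\to(1-e_n)Y^+(1-e_n),\qquad\nu_n\colon F_n\to(e_{n+1}-e_n)Y_{k_{n+1}}(e_{n+1}-e_n),
\]
with $q\mu_n=\id$, increasing $k_{n+1}$ as needed. Connect the algebras $e_nY_{k_n}e_n\oplus F_n$ by $(y,c)\mapsto(y+\nu_n(c),c)$. Their embeddings $(y,c)\mapsto y+\mu_n(c)$ in $Y^+$ are compatible up to summable errors, and induce an isomorphism of the limit with $Y^+$. So $Y^+$ has a filtration $(Y_n^+)$ of dimension at most $d$, with $q(Y_n^+)=F_n$. By the usual perturbation of matrix units, after conjugating each $\varphi_i$ by a unitary in $1+Y$, we may assume that it maps stages into stages.

Now put
\[
Y'=\{\gamma\in C([0,1],Y^+):q\gamma\equiv c,\ \gamma(0)=\varphi_0(c),\ \gamma(1)=\varphi_1(c)\text{ for some }c\in P\}.
\]
This is continuous over $X$. It is an extension of $P$ by the suspension of $Y$ with boundary class $\pm\xi$, so it represents the fibre. The paths with $c\in F_n$ and values in a sufficiently large stage of $Y^+$ form a filtration of dimension at most $d+1$.

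Let $p$ be as in the hypothesis. By (P3), after passing to matrices and replacing $p$ by a multiple, there is a path of unitaries $w_t$ over the unitization of $Y^+$ with $w_0=1$ and $w_1\varphi_0(p)w_1^*=\varphi_1(p)$. Since $q(w_1)$ commutes with $p$, we may replace $w_t$ by $w_t\varphi_0(q(w_t))^*$. Then $t\mapsto w_t\varphi_0(p)w_t^*$ is a full projection over $Y'(I)$. Finally, tensor $Y'$, $Y^+$ and $P$ with $\K$.
\end{proof}

An approximate morphism between filtered algebras is \emph{strict} if it is represented by homomorphisms from an exhausting sequence of stages into stages of the target. Strictness is preserved by $\sim$, direct sums and composites. Every approximate morphism from an AF algebra to a filtered algebra is strict.

\begin{proposition}\label{prop:model}
There are a $3$-model $B$, an equivariant homomorphism $\pi\colon B\to D$ mapping stages into stages, and an invertible $\alpha\in KK(X;A,B)$ with $\pi\alpha=\rho$. Moreover, there are a strict, full $\eta\colon B\rightsquigarrow D$ and $r\colon D\rightsquigarrow D$ with $[\eta]=[r\pi]$.
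\end{proposition}
\begin{proof}
We work in $E(X)$, with translation $\Sigma$, and identify $\Sigma^2$ with the identity. Apply Lemma~\ref{lem:cover}(ii) twice to obtain exact triangles
\[
N_1\to P_0\xrightarrow{f_0}A\to\Sigma N_1,\qquad N_2\to P_1\xrightarrow{f_1}N_1\to\Sigma N_2 .
\]
Here $f_0$ is onto on $K_0$ of all subquotients, so all subquotients of $N_1$ over $X$ have trivial $K_1$, and the lemma does apply to $N_1$. The subquotients of $N_2$ also have trivial $K_1$, and their $K_0$-groups embed in those of $P_1$. Hence $H(I)=K_0(N_2(I))$ is a distributive family.

Let $\mathrm{pr}\colon D_H\to D$ induce the projection onto $G$, and realize the projection onto $H$ by Lemma~\ref{lem:cover}(i). Each $N_2(I)$ lies in the bootstrap class, because $I$ does. So $D_H\to D\oplus N_2$ is invertible by Proposition~\ref{prop:E}(i).

Let $M$ be the cone of the composite $d\colon P_1\to N_1\to P_0$. The octahedral axiom gives a triangle $\Sigma N_2\to M\to A\xrightarrow{g}N_2$ with $gf_0=0$. In particular, $g$ vanishes on $K_0$. Let $C$ be the cone of $(\rho,g)\colon A\to D\oplus N_2$. By the octahedral axiom for $A\to D\oplus N_2\to N_2$, the object $C$ is also the cone of a morphism $M\to D$.

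Let $\xi_0$ be the composite $P_0\to M\to D$. It kills the image of $d$, which contains each $G(I)$. By Lemma~\ref{lem:fibre}, its fibre is a $1$-model $Y_1$. The octahedral axiom for $P_0\to M\to D$ gives a morphism $\xi_1\colon P_1\to Y_1$ which lifts $\pm d$ and has fibre $\Sigma^{-2}C\cong C$. Since $K_0(Y_1(I))\to K_0(P_0(I))$ is injective and $d$ kills $G(I)$, so does $\xi_1$. Hence $C$ is represented by a $2$-model $Y$.

Thus $A$ is the fibre of a morphism $D_H\to Y$, which kills $(\lambda(x),0)$ over $I_x$ for every $x\in V(A)$. A third use of Lemma~\ref{lem:fibre} gives a $3$-model $B\subseteq C([0,1],Y^+)$, a map $q\colon B\to D_H$, and an equivalence $\alpha$ with $\pi\alpha=\rho$, where $\pi=\mathrm{pr}\circ q$. Proposition~\ref{prop:E}(ii) transfers this to $KK(X)$.

We next construct a strict, full $\omega\colon Y^+\rightsquigarrow D$. Fix finitely many conditions $b\in Y^+(I)$, and finitely many conditions $I\subseteq I_{(b-2\delta)_+}$ with $b\ge0$, all with $I$ compact. Choose a stage $S$ of $Y^+$ which almost contains these elements $b$.

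For each primitive ideal $\mathfrak p$ of $A$, choose a finite-dimensional representation $\omega_{\mathfrak p}$ of $S/(S\cap Y^+(\mathfrak p))$ which almost attains the norms of the $b$ modulo $Y^+(\mathfrak p)$. Since $\mathfrak p$ is prime, there is a projection $e_{\mathfrak p}\notin D(\mathfrak p)$, in a stage of $D$, which lies in $D(I)$ for each listed $I\not\subseteq\mathfrak p$. Each map $\omega_{\mathfrak p}\otimes e_{\mathfrak p}$ almost respects the conditions of the first kind. For a condition of the second kind and $I\not\subseteq\mathfrak p$, we have $\|\omega_{\mathfrak p}(b)\|>3\delta/2$, and by compactness finitely many of these $e_{\mathfrak p}$ generate $D(I)$. Finite direct sums of the maps $\omega_{\mathfrak p}\otimes e_{\mathfrak p}$ therefore define $\omega$.

The maps $\ev^{(n)}=\bigoplus_{j=0}^n\ev_{j/n}$ form a strict, full approximate morphism $B\rightsquigarrow Y^+$. Each $\ev_t$ is homotopic to $\ev_0=\varphi_0q$. Diagonalizing the witnesses, we see that $(\ev^{(n)})$ has the same class as $((\varphi_0q)^{\oplus(n+1)})$. Composing with $\omega$ gives a strict, full $\eta_0$ with $[\eta_0]=[r_0q]$ for some $r_0\colon D_H\rightsquigarrow D$. Let $\gamma$ be an automorphism of $D_H$ inducing $(g,h)\mapsto(g,-h)$. Then $r_0\oplus r_0\gamma$ kills $H$, so it is equivalent to $r\circ\mathrm{pr}$ for some $r$. Take $\eta=\eta_0\oplus r_0\gamma q$.
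\end{proof}

\section{Approximate subhomogeneity}\label{sec:ASH}

We keep the notation of Proposition~\ref{prop:model}, and put $\beta=\alpha^{-1}$, so that $\rho\beta=\pi$.

\begin{lemma}\label{lem:stable}
There are $\psi\colon A\rightsquigarrow B$ and $\theta\colon B\rightsquigarrow A$ such that
\begin{enumerate}
\item[(i)] $\rho\theta$ is strict;
\item[(ii)] $\theta\psi\oplus w\rho\sim\id_A\oplus w'\rho$ for some $w,w'\colon D\rightsquigarrow A$;
\item[(iii)] $\psi\theta\oplus z\rho\theta$ is strict for some $z\colon D\rightsquigarrow B$.
\end{enumerate}
Here $w,w',z$ may depend on the reindexing used to form the composites.
\end{lemma}
\begin{proof}
There are full approximate morphisms $t\colon D\rightsquigarrow A$ and $s\colon D\rightsquigarrow B$: send each minimal projection $e$ of a stage to a full projection over $I_e$. By Lemma~\ref{lem:finite} there are $\psi$ and $\theta$ with
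\[
[\psi]=\langle\alpha\rangle+[s_1\rho],\qquad[\theta]=\langle\beta\rangle+[t_1\eta]=\langle\beta\rangle+[t_2\pi],
\]
where $s_1,t_1$ are of the form $s^m,t^m$, and $t_2=t_1r$. Then $[\rho\theta]=[\pi]+[\rho t_1\eta]$. Since $\rho t\eta$ is full, after enlarging $t_1$ and $\theta$ together we have $\rho\theta\sim\pi\oplus\rho t_1\eta$. So $\rho\theta$ is strict and full.

Lemma~\ref{lem:product}, together with $[\pi\psi]=[\rho]+[\pi s_1\rho]$ and $[\rho\theta]=[\pi]+[\rho t_2\pi]$, gives
\[
[\theta\psi]=[\id_A]+[(\theta s_1\oplus t_2)\rho],\qquad[\psi\theta]=[\id_B]+[(\psi t_2\oplus s_1)\pi].
\]
Apply Lemma~\ref{lem:finite} with the full morphisms $t\rho$ and $s\rho\theta$, respectively. This gives (ii) and (iii), since $\id_B$, $\pi$, $\rho\theta$ and all approximate morphisms from $D$ to $B$ are strict.
\end{proof}

\begin{proposition}\label{prop:limit}
$A$ is an inductive limit of stages of $B\oplus D$.
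\end{proposition}
\begin{proof}
We construct stages $C_n$ of $B\oplus D$, homomorphisms $c_n\colon C_n\to C_{n+1}$, completely positive contractions $u_n\colon A\to B\oplus D$ and $v_n\colon B\oplus D\to A$, and finite sets $\F_n\subseteq A$ and $\G_n\subseteq C_n$. We require that $v_n$ is $(\G_n,2^{-n})$-multiplicative and that
\begin{equation}\label{eq:inter}
\|v_nu_n(a)-a\|<2^{-n}\quad(a\in\F_n),\qquad\|u_{n+1}v_n(x)-c_n(x)\|<2^{-n}\quad(x\in\G_n).
\end{equation}
The sets $\F_n$ increase to a dense subset of the unit ball, and $v_n(\G_n)\subseteq\F_{n+1}$. The set $\G_n$ contains $c_{n-1}(\G_{n-1})$, contains $u_n(\F_n)$ up to $2^{-n}$, and contains the images of the first $n$ terms of dense sequences in the unit balls of $C_1,\dots,C_n$.

Given these data, the maps $v_n$ converge to a homomorphism $\varinjlim C_n\to A$. It is onto by the first inequality in \eqref{eq:inter} and isometric by the second.

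In the construction, $\approx$ means agreement on the relevant finite set, after unitary conjugation, up to a small fraction of the current tolerance. Each term of an approximate morphism is chosen so far out that it almost respects the finitely many relations obtained before it. Homomorphisms on stages of $D$ are equivariant, and are extended to $D$ by conditional expectations.

The map $u_n$ has the form
\[
u_n=(\psi_k\oplus s\rho,\ \rho),
\]
where $s\colon F\to B$ is a homomorphism on a stage $F$ of $D$. This stage almost contains $\rho(\F_n)$ and contains the $D$-component of the range of $c_{n-1}$. By Lemma~\ref{lem:stable}(ii), once $F$ is fixed, $k$ can be taken so large that for all large $l$ there are homomorphisms $w,w'\colon F\to A$ with
\begin{equation}\label{eq:first}
\theta_l\psi_k\oplus w\rho\approx\id_A\oplus w'\rho\quad\text{on }\F_n.
\end{equation}
This places no condition on $s$; for $n=1$ take $s=0$. Given $u_n$, choose a large stage $S$ of $B$, put $C_n=S\oplus F$, and choose $\G_n$.

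\emph{Construction of $v_n$.} Choose $l$ so large that \eqref{eq:first} and the following hold on $\F_n$ and $\G_n$, respectively. First, $\rho\theta_l$ is close to a homomorphism $\kappa$ from $S$ to a stage $F^\sharp\supseteq F$ of $D$. Second, for all large $k'$ there is a homomorphism $z\colon F^\sharp\to B$ such that
\begin{equation}\label{eq:second}
\psi_{k'}\theta_l\oplus z\kappa\ \text{ is close to a homomorphism from $S$ to a stage of $B$.}
\end{equation}
This is possible by Lemma~\ref{lem:stable}(i) and (iii). Note that \eqref{eq:second} persists when a summand is added to $z$.

For each minimal projection $e\in F$, the element $w'(e)\oplus\theta_ls(e)$ is close to a projection in $I_e$. Its image under $\lambda$ is at most $N[e]$, for some $N\ge1$ independent of $e$. Apply Lemma~\ref{lem:shrink} with $\delta=1/(4N)$, and let $\sigma,\chi,\chi'$ now denote terms far out in those sequences, with $\sigma$ and $\chi'$ multiplicative on $F^\sharp$. By (R1) and (P2), $\chi w'\oplus\chi\theta_ls$ is, up to a small perturbation, equivalent to a summand of $\sigma|_F$. So there is a homomorphism $\sigma''\colon F\to A$ with
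\[
\sigma|_F\approx\chi w'\oplus\chi\theta_ls\oplus\sigma''.
\]
Let $\sigma'\colon F\to A$ be a homomorphism close to $\chi w\oplus\sigma''$, and put $v_n(b,d)=\chi\theta_l(b)\oplus\sigma'(d)$. By \eqref{eq:first}, on $\F_n$ we have
\begin{align*}
v_nu_n&\approx\chi(\theta_l\psi_k\oplus w\rho)\oplus\chi\theta_ls\rho\oplus\sigma''\rho\\
&\approx\chi\oplus(\chi w'\oplus\chi\theta_ls\oplus\sigma'')\rho\approx\chi\oplus\sigma\rho\approx\id_A.
\end{align*}
Conjugating $v_n$ gives the first inequality in \eqref{eq:inter}.

\emph{Construction of $u_{n+1}$ and $c_n$.} On $S$ we have $\rho v_n\approx\chi'\rho\theta_l\approx\chi'\kappa$, and on $F$ we have $\rho v_n\approx\rho\sigma'$. So $\rho v_n$ is close on $\G_n$ to a homomorphism from $C_n$ to a stage of $D$. Choose $\F_{n+1}$, and a stage $F'$ which contains the range of this homomorphism and almost contains $\rho(\F_{n+1})$, $\chi'(F^\sharp)$ and the unitaries just used. Then choose $k'$ large enough for \eqref{eq:second} and for the next instance of \eqref{eq:first}.

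For a minimal projection $e\in F^\sharp$, the element $\psi_{k'}\sigma(e)\oplus z(e)$ is close to a projection in $B(I_e)$, while $\chi'(e)$ generates $D(I_e)$. Let $s'\colon F'\to B$ send each minimal projection $f$ to a large multiple of a full projection of $B(I_f)$. After adding a summand to $z$, we then have $s'\chi'\approx\psi_{k'}\sigma\oplus z$ on $F^\sharp$. Put $u_{n+1}=(\psi_{k'}\oplus s'\rho,\rho)$. On $S$, the first component of $u_{n+1}v_n$ is approximately
\[
\psi_{k'}\chi\theta_l\oplus s'\chi'\kappa\approx\psi_{k'}(\chi\oplus\sigma\rho)\theta_l\oplus z\kappa\approx\psi_{k'}\theta_l\oplus z\kappa .
\]
By \eqref{eq:second}, it is close to a homomorphism into a stage. On the finite-dimensional summand $F$, that component is an orthogonal, almost multiplicative map, so the same is true there. Unitaries can be approximated in stages. Hence $u_{n+1}v_n$ is close on $\G_n$ to a homomorphism $c_n$ from $C_n$ to a stage of $B\oplus D$. This completes the induction.
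\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We no longer assume that $A$ is stable. Clearly (ii) implies (i). Ideals of ASH algebras are ASH, hence nuclear and in the UCT class, so (i) implies (iii) by Proposition~\ref{prop:nec}. Proposition~\ref{prop:rho}, applied to $A\otimes\K$, shows that (iii) implies (iv). Conversely, an embedding as in (iv) gives a rank map after tensoring $K_0$ with $\Q$.

Assume (iii). By Proposition~\ref{prop:limit}, $A\otimes\K$ has a filtration $(S_n)$ of dimension at most three. After one unitary conjugation, an increasing approximate unit of projections $p_n$ of $A\otimes e_{11}$ lies in $\bigcup_kS_k$. For rapidly increasing $k_n$, the corners $p_nS_{k_n}p_n$ form a filtration of $A$ of dimension at most three. This proves (ii).
\end{proof}

\section{Extensions}\label{sec:ext}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Clearly (i) implies (ii). Under (ii), a relation $x+z=y+z$ can be moved into a subhomogeneous subalgebra, as in \cite[Lemma~5.4]{LZ}. There $x$ and $y$ have equal ranks, so \eqref{eq:ranks} gives (T), which is (iii).

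Assume (T). Give $G=K_0(A)\otimes\Q$ the cone of positive rational multiples of classes of projections. By (T), this cone is proper and the natural map $\lambda$ satisfies (R1). Condition (R2) is trivial. By Theorem~\ref{thm:A}, it remains to prove that $G^+$ has refinement.

After clearing denominators, suppose that $a+b$ and $c+d$ in $V(A)$ agree in $K_0(A)$. By (T) they generate the same ideal $I$; let $k\in K_0(I)$ be their difference. Since $A/J$ has stable rank one, $K_0(I/(I\cap J))\to K_0(A/J)$ is injective. So $k$ comes from $K_0(I\cap J)$. The ideals of $J$ are totally ordered, so we may assume that $I\cap J\subseteq I_a$. Thus $k$ comes from some $k_0\in K_0(I_a)$ which vanishes in $K_0(A)$.

By (T), every state on $K_0(I_a)$ kills $k_0$. Hence some multiple $n([a]-k_0)$ is the class of a full element $a'\in V(I_a)$. Now $a'+nb$ and $nc+nd$ are full in $I$ and agree in $K_0(I)$. By (P3) they have a common multiple, which we refine in $V(A)$. Since $\lambda(a')=n\lambda(a)$, this gives a refinement in $G^+$.
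\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix an irrational number $\vartheta$. On $\Q^5$, with coordinates $(l,a_1,b_1,a_2,b_2)$, put $\tau=l+\vartheta(b_1+b_2)$. Call a nonzero element positive if $\tau>0$ and, for $i=1,2$, either $a_i>0$ or $a_i=b_i=0$. This cone is an increasing union of simplicial cones. The $n$-th is generated by $(1,0,0,0,0)$ and four elements with $(a_i,b_i)=(1,\pm n)$, the other pair zero, and $2^{-n-1}<\tau<2^{-n}$.

Let $J$ be the corresponding stable AF algebra. Its nonzero proper ideals are $I_1$, $I_2$ and $L=I_1\cap I_2$, where $K_0(I_i)$ has coordinates $(l,a_i,b_i)$. Let $x_i\in K_0(I_i)$ be the basis vector for $b_i$.

Let $C$ be the Bunce--Deddens algebra with $K_0(C)=\Q$ and $K_1(C)=\Z$. As in \cite[Proposition~4.3]{LZ}, the UCT for unital extensions \cite{GR} gives a unital extension
\[
0\to J\to A\to C\to0\qquad\text{with}\qquad\delta_1(1)=x_1-x_2.
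\]
The algebra $A$ is nuclear, of real rank zero \cite{LR} and $\Zs$-stable \cite{TW}. Since $J$ has no nonzero unital quotient, every proper ideal of $A$ lies in $J$. So $A$ has four primitive ideals, and its ideals satisfy the UCT.

We have $K_0(A)\cong\Q^5/\Z(x_1-x_2)\oplus\Q$. Give $G_0=(\Q+\vartheta\Q)\oplus\Q^2$ the cone $\{0\}\cup\{(t,a_1,a_2):t>0,\ a_i\ge0\}$. Order $G=G_0\oplus\Q$ lexicographically, with the last coordinate dominant. Both are dimension groups. Define
\[
\lambda(l,a_1,b_1,a_2,b_2;c)=(\tau,a_1,a_2;c).
\]
Condition (R2) is clear. Suppose that $\lambda(x)\le\lambda(y)$. If $y\in V(J)$, then $x\in V(J)$, and $nx\le(n+1)y$ for all $n$ by the definition of the cone. Otherwise $y$ is full in $A$. A trace which is finite on $y$ is then bounded, so it vanishes on the stable ideal $J$ and is a multiple of $c$. Thus (R1) holds, and $A$ is ASH by Theorem~\ref{thm:A}.

Suppose that $A$ has a filtration $(S_n)$ of dimension at most two. For large $n$, each $x_i$ comes from $K_0(S_n\cap I_i)$, and the two classes agree in $K_0(S_n)$. Let $r$ be their common rank function. An irreducible representation which kills $S_n\cap L$ kills one of the ideals $S_n\cap I_i$, so $r$ vanishes on it. By compactness and real rank zero, as in Lemma~\ref{lem:step}, there are $m$, an integer $N$ and a projection $e\in S_m\cap L$ with $|r|\le N\hat e$ on $S_m$.

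Hence $r+N\hat e$ defines an additive, locally constant function, with values in the nonnegative integers, on the representations of $eS_me$. This corner has a recursive subhomogeneous decomposition with base spaces of dimension at most two \cite[Theorem~2.16]{Phi}. Complex Grassmannians are simply connected, so a projection of prescribed rank extends from a closed subset of any such space. By induction over the decomposition, $r+N\hat e=\hat f$ for a projection $f$ over $eS_me\subseteq L$.

Extend $\tau$ from $V(J)$ to $V(A)$ by $\infty$. Then \eqref{eq:ranks} gives
\[
\vartheta=\tau(x_1)=\tau(f)-N\tau(e)\in\tau(K_0(L))=\Q,
\]
a contradiction.
\end{proof}

\end{document}
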